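\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Ter}[equation]{Terminology}
\newtheorem{Not}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Exa}[equation]{Example}

\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\cat}[1]{\mathscr{#1}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\F}{\mathcal{F}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\cone}{cone}
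\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Fl}{Fl}

\title{Rational $K$-theory and finite \'etale descent\\ in tensor triangular geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that neither rational nor $K(1)$-local algebraic $K$-theory satisfies descent along all faithful Galois extensions of commutative ring spectra. Both fail for $C^*(\mathbb{RP}^7;\Z/16)\to C^*(S^7;\Z/16)$. We also determine what remains true. Along Galois extensions of tensor-triangulated categories, rational $K$-theory always descends to the family of abelian subgroups having at most one noncyclic Sylow subgroup, and no smaller family works.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this note we decide whether the rational algebraic $K$-theory of commutative ring spectra satisfies Galois descent. Galois extensions are understood in the sense of Rognes \cite{Rog08}, and we treat them as finite \'etale morphisms of tensor-triangulated categories, as in Sanders \cite{San22}. The model is the following theorem about ordinary rings.

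\begin{Thm}[\cite{Tho85,CMNN20}]\label{thm:classical}
Let $A\to B$ be a $G$-Galois extension of commutative rings. Then $K_*(A)\otimes\Q\cong (K_*(B)\otimes \Q)^G$, and $L_{K(1)}K(A)\simeq (L_{K(1)}K(B))^{hG}$ at every prime.
\end{Thm}

Clausen--Mathew--Naumann--Noel \cite{CMNN20} proved that these conclusions, and their analogues at every height, hold for a Galois extension of ring spectra provided that the transfer $K_0(B)\otimes\Q\to K_0(A)\otimes\Q$ is surjective. For a faithful extension this condition is equivalent to
\begin{equation}\label{eq:condition}
[B]=|G|\cdot[A]\quad\text{in } K_0(A)\otimes\Q .
\end{equation}
They verified it in many cases. To our knowledge it has remained open whether it always holds. It does not, and both parts of Theorem~\ref{thm:classical} fail with it.

\begin{Thm}\label{thm:counter}
Let $p$ be a prime and let $C_p$ act on $S^7\subset\mathbb C^4$ by scalars. Then
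\[
A=C^*(S^7/C_p;\Z/p^4)\longrightarrow B=C^*(S^7;\Z/p^4)
\]
is a faithful $C_p$-Galois extension of commutative ring spectra, and:
\begin{enumerate}
\item the class $[B]-p[A]$ is a nonzero element in the kernel of $K_0(A)\otimes\Q\to K_0(B)\otimes\Q$;
\item at every prime $\ell\neq p$, the map $L_{K(1)}K(A)\to (L_{K(1)}K(B))^{hC_p}$ is not injective on~$\pi_0$.
\end{enumerate}
\end{Thm}

One can still try to recover $K_*(A)\otimes\Q$ as the limit of the groups $K_*(B^{hH})\otimes\Q$, with $H$ ranging over a family $\F$ of subgroups. We call this \emph{$\F$-descent}. Our second theorem identifies the families for which it always holds; the terminology is explained in Section~\ref{sec:galois}.

\begin{Thm}\label{thm:family}
For a family $\F$ of subgroups of a finite group $G$, the following are equivalent:
\begin{enumerate}
\item rational $K$-theory satisfies $\F$-descent along every $G$-Galois algebra in every tt-category;
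\item $\F$ contains every abelian subgroup of $G$ which has at most one noncyclic Sylow subgroup.
\end{enumerate}
If $G$ is a $p$-group, these are also equivalent to:
\begin{enumerate}
\item[(c)] rational $K$-theory satisfies $\F$-descent along every faithful $G$-Galois extension of commutative ring spectra.
\end{enumerate}
\end{Thm}

The closest earlier results are \cite[Theorems E and F]{CMNN24}. They apply to arbitrary group actions, and give descent to the cyclic subgroups for $\Z$-linear categories and to the abelian subgroups for $\MU$-linear categories. For Galois extensions, Theorem~\ref{thm:family} removes the complex orientation and supplies a matching lower bound.

Our examples do not conflict with the Ausoni--Rognes conjecture \cite{AR08}, which concerns the $T(n+1)$-local $K$-theory of $K(n)$-local rings. That conjecture is proved for $p$-groups in \cite{CMNN24}, and a proof for all finite groups has been announced by Burklund--Clausen; see \cite[Remark~3.30]{Jin26}.

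We take from \cite{San22} the recognition of finite \'etale morphisms by their trace forms. For separable algebras, a splitting of bimodules and an idempotent completion together produce modules. In Section~\ref{sec:doubles} we prove a similar fact for algebras which are not separable: every retract of the underlying object of a $D$-module is a module over $D\times_{D\otimes D}D$. After setting up Galois algebras in Section~\ref{sec:galois}, we use this fact twice. In Section~\ref{sec:descent} it lets us replace $BG$ by a finite complex, which gives the positive half of Theorem~\ref{thm:family}. In Section~\ref{sec:examples} it produces periodic modules whose Herbrand quotients obstruct descent.

\section{Doubles of commutative algebras}\label{sec:doubles}

We start with a general construction which involves neither groups nor $K$-theory.

\begin{Ter}
In this section $\cat C$ is a presentably symmetric monoidal stable $\infty$-category. Throughout the paper, \emph{algebra} means commutative ($\mathbb E_\infty$) algebra. We say that an object of $\cat C$ \emph{admits a $D$-module structure} if it is equivalent to the underlying object of a $D$-module. For a space $X$ and an object $Y$, we write $C^*(X;Y)$ for the limit of the constant diagram on $X$ with value $Y$. When a group acts on $X$ and $Y$, it acts on $C^*(X;Y)$ by conjugation.
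\end{Ter}

\begin{Rem}
If $D$ is separable, a bimodule section of $D\otimes D\to D$ averages any map between the underlying objects of two $D$-modules into a module map. For a general $D$ there is no such section. We will instead split the map $D\otimes D\to D\otimes_PD$ on the other side, for a suitable algebra $P\to D$.
\end{Rem}

\begin{Def}
The \emph{double} of an algebra $D$ is the pullback of algebras
\[
D^{(2)}:=D\times_{D\otimes D}D
\]
along the two inclusions $D\to D\otimes D$. The \emph{iterated doubles} of $D$ are $D_0:=D$ and $D_{j+1}:=D_j^{(2)}$.
\end{Def}

\begin{Rem}\label{rem:double}
Composing the defining square with the multiplication of $D$ shows that the two projections $D^{(2)}\to D$ are homotopic as algebra maps. Every $D_j$ lies in the thick tensor-ideal generated by $D$. Exact symmetric monoidal functors preserve doubles. Finally, tensoring two defining squares gives an algebra map $D^{(2)}\otimes E^{(2)}\to(D\otimes E)^{(2)}$.
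\end{Rem}

\begin{Exa}\label{exa:double}
If $I\to\unit$ is the fiber of the unit of $D$, then $I\otimes I\to\unit$ is the fiber of the unit of $D^{(2)}$. Hence the double of $\Z/m$ in $\Mod_\Z$ is $\Z/m^2$. If $X$ is a finite $G$-complex, the double of $C^*(X;\Z)$ in $\Fun(BG,\Mod_\Z)$ is $C^*(X*X;\Z)$, because the join is the homotopy pushout of $X\leftarrow X\times X\to X$.
\end{Exa}

\begin{Prop}\label{prop:lift}
Let $X$ and $Y$ be $D$-modules. Every map between their underlying objects lifts to a map of $D^{(2)}$-modules.
\end{Prop}

\begin{proof}
Put $P=D^{(2)}$. Let it act on $X$ through the first projection and on $Y$ through the second. Let $D\otimes_PD$ be the pushout of the two projections, with its canonical map $c\colon D\otimes D\to D\otimes_PD$.

The internal hom $\hom(X,Y)$ is a $D\otimes D$-module. Maps $X\to Y$ in $\cat C$ correspond to $D\otimes D$-linear maps $D\otimes D\to\hom(X,Y)$, and $P$-linear maps correspond to $D\otimes D$-linear maps $D\otimes_PD\to \hom(X,Y)$. Forgetting $P$-linearity is precomposition with $c$.

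The square defining $P$ induces an algebra map $r\colon D\otimes_PD\to D\otimes D$ which restricts to the two inclusions on the two factors. Thus $rc\simeq\mathrm{id}$ as algebra maps, so $r$ is a $D\otimes D$-linear retraction of $c$. Precomposition with $r$ gives the lift. By Remark~\ref{rem:double}, the two $P$-module structures on $Y$ are identified by an equivalence lying over the identity, so the choice of projections does not matter.
\end{proof}

\begin{Cor}\label{cor:modules}
Let $D$ be an algebra in $\cat C$.
\begin{enumerate}
\item Every retract in $\cat C$ of a $D$-module admits a $D^{(2)}$-module structure.
\item Every object of the thick tensor-ideal generated by $D$ admits a $D_j$-module structure for some $j$.
\end{enumerate}
\end{Cor}

\begin{proof}
Let $X$ be a retract of the $D$-module $Y$, and let $e$ be the composite $Y\to X\to Y$. Lift $e$ to a $D^{(2)}$-linear map $\tilde e$. We do not claim that $\tilde e$ is idempotent. Nevertheless, the colimit of $Y\xrightarrow{\tilde e}Y\xrightarrow{\tilde e}\cdots$ is a $D^{(2)}$-module, and its underlying object is the telescope of $e$, which is $X$. This proves (a).

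By Proposition~\ref{prop:lift}, the cone of any map in $\cat C$ between $D_j$-modules admits a $D_{j+1}$-module structure. Together with (a), this shows that the objects admitting a $D_j$-module structure for some $j$ form a thick subcategory. It contains every object $D\otimes Z$, which proves (b).
\end{proof}

\begin{Rem}
The algebras $D_j$ are partial totalizations of the Amitsur complex of $D$, familiar from the theory of descendable algebras \cite{Mat16,MNN17}. The principle that coherent multiplicative structure appears after passing to a power of an ideal is also the theme of Burklund's work \cite{Bur22}, where it is obtained by obstruction theory.
\end{Rem}

\section{Galois algebras and finite \'etale morphisms}\label{sec:galois}

We now translate descent into a statement about the Burnside ring and describe a source of Galois extensions. From here on, $G$ is a finite group.

\begin{Ter}
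A \emph{tt-category} $\cat T$ is a presentably symmetric monoidal stable $\infty$-category which is compactly generated and in which the compact objects coincide with the rigid (dualizable) ones. Its $K$-theory is the algebraic $K$-theory of its subcategory $\cat T^c$ of compact objects. It is \emph{monogenic} if $\cat T=\Loc\langle\unit\rangle$. In that case it is the category of modules over the commutative ring spectrum of endomorphisms of $\unit$ \cite[Proposition~7.1.2.7]{HA}.
\end{Ter}

\begin{Rem}\label{rem:sanders}
We use the following results of Sanders, applied to homotopy categories. A rigid commutative algebra is separable exactly when its trace form is nondegenerate \cite[Corollary~2.38]{San22}. A coproduct-preserving tensor functor $f^*$ between tt-categories is finite \'etale, meaning extension of scalars along a compact separable algebra, exactly when its right adjoint $f_*$ is conservative, $f_*$ preserves compact objects, and the trace form of $f_*\unit$ is nondegenerate \cite[Lemma~4.6 and Theorem~4.8]{San22}.
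\end{Rem}

\begin{Def}
A \emph{$G$-Galois algebra} in a tt-category $\cat T$ is a compact algebra $\Gamma$ with a $G$-action such that $\Gamma\otimes-$ is conservative and the canonical map $\Gamma\otimes\Gamma\to\prod_G\Gamma$ is an equivalence. For a finite $G$-complex $X$ we define the algebra
\[
\Gamma(X):=C^*(X;\Gamma)^{hG}.
\]
In particular $\Gamma(G/H)=\Gamma^{hH}$.
\end{Def}

\begin{Lem}\label{lem:gamma}
Let $\Gamma$ be a $G$-Galois algebra in $\cat T$.
\begin{enumerate}
\item $\Gamma$ generates $\cat T^c$ as a thick tensor-ideal.
\item Each $\Gamma(X)$ is compact. We have $\Gamma(\mathrm{pt})\simeq\unit$ and $\Gamma(X\times Y)\simeq\Gamma(X)\otimes\Gamma(Y)$, and pullbacks of finite $G$-sets are sent to pushouts of algebras.
\item $\Gamma(-)$ sends homotopy pushouts to pullbacks, and it inverts every $G$-map which is a nonequivariant homotopy equivalence.
\item If $X$ is a finite $G$-set then $\Gamma(X)$ is separable. A $\Gamma(X)$-module is then compact if and only if its underlying object is compact.
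\end{enumerate}
\end{Lem}

\begin{proof}
An object right orthogonal to all $\Gamma\otimes c$ with $c\in\cat T^c$ is killed by the dual $\Gamma^\vee$. It is then killed by $\Gamma$, which is a retract of $\Gamma\otimes\Gamma^\vee\otimes\Gamma$, and so it vanishes. Thus the compact objects $\Gamma\otimes c$ generate $\cat T$, which gives (a).

Since $\Gamma$ is rigid, $\Gamma\otimes-$ preserves limits. Letting $G$ act on the second factor of $\Gamma\otimes\Gamma\simeq\prod_G\Gamma$, we obtain natural equivalences of $\Gamma$-algebras
\[
\Gamma\otimes\Gamma(X)\simeq C^*(X;\Gamma\otimes\Gamma)^{hG}\simeq C^*(X;\Gamma).
\]
The right-hand side is compact, so $\Gamma(X)$ is compact by (a). The other claims of (b) and (c) hold for $C^*(-;\Gamma)$, and extension of scalars to $\Gamma$ is conservative.

For a finite $G$-set $X$, the trace form of $\Gamma(X)$ becomes that of the split algebra $\prod_X\Gamma$ after extension of scalars. It is therefore nondegenerate, and $\Gamma(X)$ is separable by Remark~\ref{rem:sanders}. Every $\Gamma(X)$-module is consequently a retract of the free module on its underlying object. This gives one implication in (d), and the compactness of $\Gamma(X)$ gives the other.
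\end{proof}

\begin{Rem}
For a commutative ring spectrum $A$, the $G$-Galois algebras in $\Mod_A$ are the faithful $G$-Galois extensions of $A$. This follows from $\Gamma(\mathrm{pt})\simeq\unit$ and the dualizability of Galois extensions \cite[Proposition~6.2.1]{Rog08}.
\end{Rem}

\begin{Not}\label{not:burnside}
Let $\Omega(G)$ be the Burnside ring. By Lemma~\ref{lem:gamma}, the assignment $X\mapsto[\Gamma(X)]$ defines a ring homomorphism
\[
\gamma\colon\Omega(G)\otimes\Q\to K_0(\cat T^c)\otimes\Q .
\]
A finite $G$-complex $X$ has an Euler characteristic $[X]\in\Omega(G)$, whose mark at a subgroup $H$ is $\chi(X^H)$. Induction on cells gives $\gamma[X]=[\Gamma(X)]$. We write $e_H\in\Omega(G)\otimes\Q$ for the idempotent whose mark is $1$ at the conjugates of $H$ and $0$ elsewhere. If an element of $\ker\gamma$ has nonzero mark at $H$, then multiplying it by $e_H$ shows that $\gamma(e_H)=0$.
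\end{Not}

\begin{Def}
For a finite $G$-set $X$, put $M_*(X):=K_*(\Mod_{\Gamma(X)}(\cat T)^c)\otimes\Q$. Let $\F$ be a family of subgroups, that is, a nonempty collection closed under conjugation and passage to subgroups. We say that rational $K$-theory satisfies \emph{$\F$-descent along $\Gamma$} if the map
\[
K_*(\cat T^c)\otimes\Q\longrightarrow\lim_{G/H,\ H\in\F}M_*(G/H)
\]
to the limit over the orbit category is an isomorphism.
\end{Def}

\begin{Lem}\label{lem:dress}
Rational $K$-theory satisfies $\F$-descent along $\Gamma$ if and only if $\gamma(e_H)=0$ for all $H\notin\F$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:gamma}(d), restriction of scalars along $\Gamma(Y)\to\Gamma(X)$ preserves compact objects for every map of finite $G$-sets $X\to Y$. With these transfers, Lemma~\ref{lem:gamma}(b) makes $M_*$ a Mackey functor. The Burnside ring acts on $M_*(\mathrm{pt})$ through $\gamma$.

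Let $e$ be the sum of the $e_H$ over the conjugacy classes in $\F$. It restricts to $1$ on every subgroup in $\F$, and it is a rational combination of orbits $G/H$ with $H\in\F$. So the summand $(1-e)M_*$ vanishes on these orbits, while $eM_*$ is projective relative to them and satisfies $\F$-descent by Dress's induction theorem \cite{Dre73}. Descent therefore holds if and only if $\gamma(1-e)$ acts as zero on the unital ring $M_*(\mathrm{pt})$.
\end{proof}

\begin{Rem}
Since $e_1=[G/1]/|G|$, descent for the trivial family amounts to the equation~\eqref{eq:condition}.
\end{Rem}

\begin{Not}
Fix a prime $p$. Let $\cat N_G$ be the thick tensor-ideal of $\Fun(BG,\Sp)$ generated by $C^*(G;\Fp)$. It contains $C^*(X;\Z/p^m)$ for every finite free $G$-complex $X$, and hence it contains every module over such an algebra.
\end{Not}

\begin{Prop}\label{prop:recognition}
Let $B$ be an algebra in $\Fun(BG,\Sp)$ which lies in $\cat N_G$. Put $\cat T_B:=\Mod_B(\Fun(BG,\Sp))$ and $\Gamma:=C^*(G;B)\in\cat T_B$.
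\begin{enumerate}
\item $\cat T_B$ is a tt-category with compact generator $\Gamma$. Right translation makes $\Gamma$ a $G$-Galois algebra with $\Gamma(G/H)\simeq C^*(G/H;B)$. The associated finite \'etale morphism is the forgetful functor $\cat T_B\to\Mod_B$.
\item If $G$ is a $p$-group then $\cat T_B\simeq\Mod_{B^{hG}}$, with $\Gamma$ corresponding to $B$. Thus $B^{hG}\to B$ is a faithful $G$-Galois extension.
\end{enumerate}
\end{Prop}

\begin{proof}
The forgetful functor $f^*\colon\cat T_B\to\Mod_B$ is conservative and preserves colimits. Coinduction $f_*$ is adjoint to it on both sides. Hence $\Gamma=f_*B$ is a compact generator, and it is clearly rigid.

The objects $Y\in\Fun(BG,\Sp)$ for which $(Y\otimes-)^{hG}$ preserves colimits form a thick tensor-ideal. It contains the coinduced objects, so it contains $B$. In $\Fun(BG,\Sp)$, every $B$-module $V$ is naturally a retract of $B\otimes V$. It follows that $V\mapsto V^{hG}$ preserves colimits on $\cat T_B$. Thus the unit of $\cat T_B$ is compact, and $\cat T_B$ is a tt-category.

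The functor $\Gamma\otimes_B-\simeq f_*f^*$ is conservative. The Galois condition comes from the isomorphism $G\times G\cong\coprod_GG$, and the formula for $\Gamma^{hH}$ comes from the freeness of right translation. Finally, $f_*$ is conservative and preserves compact objects, and the trace form of $\Gamma$ is nondegenerate because $f^*\Gamma$ is split. So $f^*$ is finite \'etale by Remark~\ref{rem:sanders}.

For (b), we show that $\cat T_B$ is monogenic. The objects $Y\in\Fun(BG,\Sp)$ with $\Gamma\otimes Y\in\Loc\langle B\rangle\subseteq\cat T_B$ form a thick subcategory. Let $Z\in\Fun(BG,\Sp)$, and let $Z_0$ be its underlying spectrum with trivial action. The projection formula gives
\[
\Gamma\otimes\Fp\otimes Z\simeq B\otimes C^*(G;\Fp)\otimes Z_0 .
\]
As $G$ is a $p$-group, $C^*(G;\Fp)$ has a finite filtration whose quotients are the trivial representation $\Fp$. Hence the displayed object lies in $\Loc\langle B\rangle$. Our thick subcategory thus contains every $\Fp\otimes Z$, so it contains $\cat N_G$ and in particular $B$. Since $\Gamma$ is a retract of $\Gamma\otimes B$ in $\cat T_B$, we conclude that $\Gamma\in\Loc\langle B\rangle$. The resulting equivalence is $V\mapsto V^{hG}$, and it sends $\Gamma$ to $B$ with its given action.
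\end{proof}

\begin{Rem}
Part (b) is a unipotence argument of the kind used in \cite[Section~5.6]{Rog08} and \cite{MNN17}.
\end{Rem}

\section{Descent to abelian subgroups}\label{sec:descent}

Throughout this section, $\Gamma$ is a $G$-Galois algebra in a tt-category $\cat T$. Our aim is to find elements in the kernel of $\gamma$.

\begin{Prop}\label{prop:cancel}
There is a finite free $G$-complex $E$ with the following property. If $X$ and $Y$ are finite $G$-complexes and there is a $G$-homeomorphism $E\times X\cong E\times Y$ over $E$, then $\Gamma(X)\simeq\Gamma(Y)$ as objects of~$\cat T$.
\end{Prop}

\begin{proof}
By Lemma~\ref{lem:gamma}(b) and (c), the double of $\Gamma(X)$ is $\Gamma(X*X)$. The iterated doubles of $\Gamma$ are therefore the algebras $\Gamma(E)$, where $E$ is the join of $2^j$ copies of $G$. By Lemma~\ref{lem:gamma}(a) and Corollary~\ref{cor:modules}(b), the unit $\unit$ admits a $\Gamma(E)$-module structure for one such $E$. The hypothesis gives an equivalence of $\Gamma(E)$-modules
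\[
\Gamma(E)\otimes\Gamma(X)\simeq\Gamma(E)\otimes\Gamma(Y),
\]
and we apply $\unit\otimes_{\Gamma(E)}-$ to it.
\end{proof}

\begin{Thm}\label{thm:upper}
If $\gamma(e_H)\neq0$, then $H$ is abelian and has at most one noncyclic Sylow subgroup.
\end{Thm}

\begin{proof}
Choose $E$ as in Proposition~\ref{prop:cancel}, and choose a faithful complex representation $V$ of $G$. The vector bundle $E\times_GV$ on the finite complex $E/G$ becomes trivial on the finite cover $E$, so its Chern character equals its rank. Some positive multiple of the bundle is therefore stably trivial, and a larger multiple is trivial. Replacing $V$ by such a multiple, we obtain an isomorphism of $G$-vector bundles $E\times V\cong E\times\mathbb C^m$, where $G$ acts trivially on $\mathbb C^m$.

Passing to manifolds of complete flags gives $E\times\Fl(V)\cong E\times\Fl(\mathbb C^m)$ over $E$. By Proposition~\ref{prop:cancel}, the element $[\Fl(V)]-m!$ lies in $\ker\gamma$. If $H$ fixes a flag, then the faithful representation $V$ restricts to a sum of characters of $H$, so $H$ is abelian. Thus our element has mark $-m!$ at each nonabelian $H$, and $\gamma(e_H)=0$ for such $H$.

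Now let $H$ be abelian with two noncyclic Sylow subgroups. Then $H$ has no normal subgroup of prime power order with cyclic quotient. For any group with this property, Oliver \cite{Oli75} constructs a finite contractible $H$-complex $X$ with $\chi(X^H)\ne1$. The map $G\times_HX\to G/H$ is a nonequivariant equivalence, so $[G\times_HX]-[G/H]\in\ker\gamma$ by Lemma~\ref{lem:gamma}(c). Its mark at $H$ is $|N_G(H)/H|\cdot(\chi(X^H)-1)\neq0$. Hence $\gamma(e_H)=0$.
\end{proof}

\begin{Rem}
Flag manifolds and contractible $G$-complexes are standard sources of induction theorems; compare the geometric arguments of \cite{HKR00,CMNN24}. Flag manifolds are normally used together with a complex orientation. Here Proposition~\ref{prop:cancel} takes the place of the orientation.
\end{Rem}

\section{Examples}\label{sec:examples}

To prove that $\gamma(e_H)$ can be nonzero, we need homomorphisms out of $K_0$. They will be versions of the Herbrand quotient.

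\begin{Ter}
Let $k$ be a complex oriented commutative ring spectrum with a unit $\beta\in\pi_2k$. Write $\cat A_k\subseteq\Mod_k$ for the thick subcategory of modules whose homotopy groups are finite $p$-groups. For $M\in\cat A_k$, put
\[
h(M):=\log_p|\pi_0M|-\log_p|\pi_1M| .
\]
By periodicity, a cofiber sequence gives an exact hexagon of homotopy groups. So $h$ defines a homomorphism $K_0(\cat A_k)\to\Z$.

We use $\beta$ to place the Euler class $e(V)$ of a complex representation $V$ in degree zero. By the Thom isomorphism, $C^*(S(V);k)$ is equivariantly the cone of $e(V)\colon k\to k$.
\end{Ter}

\begin{Lem}\label{lem:functional}
Let $B$ be as in Proposition~\ref{prop:recognition}. Let $N\in\Fun(BG,\Mod_k)$ be a $B\otimes k$-module whose underlying $k$-module lies in $\cat A_k$. Then there is an exact functor $\Phi\colon\cat T_B^c\to\cat A_k$ with $\Phi(\Gamma(G/H))\simeq N^{hH}$ for all $H\le G$.
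\end{Lem}

\begin{proof}
Put $\Phi(V):=(V\otimes_BN)^{hG}$. Its value on $C^*(G/H;B)$ is $C^*(G/H;N)^{hG}\simeq N^{hH}$. In particular $\Phi(\Gamma)\in\cat A_k$. Since $\Gamma$ generates $\cat T_B^c$ as a thick subcategory, all values of $\Phi$ lie in $\cat A_k$.
\end{proof}

\begin{Exa}[Cyclic groups]\label{exa:cyclic}
Let $G\subset S^1$ be cyclic of order $p^a$ with $a\geq 1$, and put $c=a+1$. Let $k=\Z[\beta^{\pm1}]:=\Z\otimes_{\MU}\MUP$, where $\MUP$ is periodic complex bordism. Let $y$ be the Euler class of the standard character, and define
\[
N:=\cone(y-p\colon k\to k)\in\Fun(BG,\Mod_k).
\]
If $H\le G$ has order $p^b$, then $k^{hH}$ is even with $\pi_0=\Z[[y]]/(p^by)$. The element $y-p$ is not a zero divisor in this ring. Hence
\begin{equation}\label{eq:values}
\pi_0N^{hH}=\Z/p^{b+1},\qquad\pi_1N^{hH}=0,\qquad h(N^{hH})=b+1 .
\end{equation}
In particular $[\Sigma k,N]=0$ in $\Fun(BG,\Mod_k)$, so the restriction $[N,N]\to[k,N]=\Z/p^{c}$ is injective. It follows that $p^c$ and $y^c$ act as zero on $N$. Therefore $N$ is a retract of
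\[
\cone(p^c)\otimes_k\cone(y^c)\otimes_kN\simeq D\otimes_\Z N,\quad\text{where } D:=C^*(S^{2c-1};\Z/p^c).
\]
By Corollary~\ref{cor:modules}(a), applied in $\Fun(BG,\Mod_k)$, the object $N$ admits a module structure over $D^{(2)}\otimes_\Z k$. By Remark~\ref{rem:double} and Example~\ref{exa:double}, there is an algebra map
\[
B:=C^*(S^{4c-1};\Z/p^{2c})\simeq(\Z/p^c)^{(2)}\otimes_\Z C^*(S^{2c-1};\Z)^{(2)}\longrightarrow D^{(2)} .
\]
The group $G$ acts freely on $S^{4c-1}$, so $B\in\cat N_G$. By Proposition~\ref{prop:recognition}, $B$ is a faithful $G$-Galois extension of
\[
A:=B^{hG}=C^*(S^{4c-1}/G;\Z/p^{2c}).
\]
Lemma~\ref{lem:functional} now provides a homomorphism $h\Phi\colon K_0(A)\to\Z$ which sends $[B^{hH}]$ to $1+\log_p|H|$.
\end{Exa}

\begin{Lem}\label{lem:spectrum}
For $k=\Z[\beta^{\pm1}]$, there is a map of spectra $K(\cat A_k)\to K(\Fp)$ which induces $h$ on $\pi_0$.
\end{Lem}

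\begin{proof}
Let $\Z[\beta]$ be the connective cover of $k$. Let $\cat A'$ be the category of perfect $\Z[\beta]$-modules killed by a power of $p$, and let $\cat A''\subseteq\cat A'$ consist of those which are also killed by a power of $\beta$. Inverting $\beta$ embeds the Verdier quotient $\cat A'/\cat A''$ fully faithfully in $\cat A_k$. This embedding is an equivalence: since $\pi_*k$ is a graded principal ideal domain, every object of $\cat A_k$ is a finite sum of shifts of modules $k/p^j$. We obtain a cofiber sequence
\[
K(\cat A'')\to K(\cat A')\to K(\cat A_k).
\]

The category $\cat A''$ consists of the $\Z[\beta]$-modules whose total homotopy is a finite $p$-group. It has a bounded t-structure whose heart is the category of finite abelian $p$-groups. The theorem of the heart \cite{Bar15} and d\'evissage \cite{Qui73} give $K(\cat A'')\simeq K(\Fp)$, with $[\Z/p^j]\mapsto j$.

Consider the exact functor $\cat A'\to\cat A''$ given by $X\mapsto\cone(\beta\colon\Sigma^2X\to X)$. By additivity, its restriction to $\cat A''$ induces the null map on $K$-theory. The induced map $K(\cat A')\to K(\cat A'')$ therefore factors through $K(\cat A_k)$. The factorization sends $[k/p^j]$ to $[\Z/p^j]$, so it induces $h$.
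\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Take $a=1$ in Example~\ref{exa:cyclic}, and put $z=[B]-p[A]$. This class maps to zero in $K_0(B)$ because $B\otimes_AB\simeq\prod_{C_p}B$. On the other hand, \eqref{eq:values} gives
\[
h\Phi(z)=1-2p\neq0 .
\]
This proves (a).

Now work at a prime $\ell\ne p$. The map $\Z=K_0(\Fp)\to\pi_0L_{K(1)}K(\Fp)$ is injective, since the $\ell$-completion of $K(\overline{\mathbb F}_p)$ is that of connective complex $K$-theory \cite{Qui72}. Applying $L_{K(1)}$ to the composite $K(A)\to K(\cat A_k)\to K(\Fp)$, we see that $z$ is nonzero in $\pi_0L_{K(1)}K(A)$. Since $p$ is invertible at $\ell$, the group $\pi_0(L_{K(1)}K(B))^{hC_p}$ injects into $\pi_0L_{K(1)}K(B)$, where $z$ vanishes. This proves (b).
\end{proof}

\begin{Rem}
The nilpotents in the coefficients are essential. With coefficients in $\Fp$, the filtration of $\Fp[C_p]$ by trivial representations gives $[B]=p[A]$. Thus the nonzero idempotent $1-[B]/p$ of $K_0(A)\otimes\Q$ is killed by base change along $\Z/p^4\to\Fp$.
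\end{Rem}

\begin{Rem}
The object $N$ is a $\Z$-linear imitation of Morava $K$-theory with trivial action. The Tate construction of the latter vanishes \cite{GS96}, and the Euler characteristics of its homotopy fixed points detect abelian $p$-subgroups \cite{HKR00}. For groups of higher rank we must leave the $\Z$-linear setting. We will use a formal group which is additive at the closed point of its base and has large finite height elsewhere.
\end{Rem}

\begin{Thm}\label{thm:lower}
Let $G$ be a nontrivial abelian $p$-group. There exist $k$, $B$ and $N$ as in Lemma~\ref{lem:functional} such that $h\Phi(\gamma(e_G))\neq0$. In particular, $\gamma(e_G)\ne0$ for the faithful $G$-Galois extension $B^{hG}\to B$.
\end{Thm}

\begin{proof}
Write $e_G=[G/G]+\sum_{H<G}c_H[G/H]$, and fix $n\geq1$ with $p^n>\sum_{H<G}|c_H|$. Embed $G=\prod_{i=1}^rC_{p^{a_i}}$ in the torus $T=(S^1)^r$ in the standard way.

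\emph{The coefficients.} Let $v_j$ be the coefficient of $y^{p^j}$ in the universal $p$-series $[p](y)$. One can write $\pi_0\MUP_{(p)}=\Z_{(p)}[x_1,x_2,\dots]$, where the $x_i$ come from homogeneous generators of $\pi_*\MU_{(p)}$ and $x_{p^j-1}=v_j$. Modulo $(p,v_1,\dots,v_{j-1})$, the series $[p](y)$ starts with $v_jy^{p^j}$; see \cite[Lectures 12--13]{Lur10}.

Let $k$ be the localization of $\MUP$ at the maximal ideal $(p,x_1,x_2,\dots)$. Let $k'$ be the quotient of the $k$-module $k$ by $p$ and by all the $x_i$ other than $v_n,\dots,v_{n+r-1}$. It is even, and
\[
R:=\pi_0k'=\Fp[v_n,\dots,v_{n+r-1}]_{\mathfrak m},\qquad\mathfrak m=(v_n,\dots,v_{n+r-1}).
\]
As a localized regular quotient, $k'$ has a unital multiplication in the homotopy category of $k$-modules \cite{Str99}. The further quotient $k'/(v_n,\dots,v_{n+r-1})$ is the underlying module of the commutative $k$-algebra $\Fp[\beta^{\pm1}]:=\Fp\otimes_{\MU}\MUP$.

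\emph{The parameters.} We choose $f_1,\dots,f_r\in\mathfrak m$ such that the elements $[p^{a_i}](f_i)$ form a system of parameters of the completion $\widehat R$. Suppose that $f_1,\dots,f_{i-1}$ have been chosen. Let $\mathfrak q$ range over the minimal primes of the ideal generated by the $[p^{a_j}](f_j)$ with $j<i$. These primes have height less than $r$, so we can pick $w\in\mathfrak m$ outside all of them.

Each $\mathfrak q$ omits some $v_j$, so the $p$-series is nonzero over the domain $\widehat R/\mathfrak q$. Hence $[p^{a_i}](y)\equiv y^d(b+y\,g(y))$ modulo $\mathfrak q$, for some integer $d$, some power series $g$ and some $b\notin\mathfrak q$. By Krull's intersection theorem, $b\notin\mathfrak q+\mathfrak m^s\widehat R$ for $s$ large. For such $s$ we have $[p^{a_i}](w^s)\notin\mathfrak q$. We take $f_i=w^s$, with $s$ large enough for every $\mathfrak q$. Finally, we lift the $f_i$ to $\pi_0k$.

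\emph{The module.} Let $y_1,\dots,y_r$ be the Euler classes of the coordinate characters of $T$. Define
\[
N:=k'\otimes_k\cone(y_1-f_1)\otimes_k\cdots\otimes_k\cone(y_r-f_r)\in\Fun(BT,\Mod_k).
\]
For $H\le G$, let $\lambda_1,\dots,\lambda_r$ be a basis of the lattice $\Lambda_H$ of characters of $T$ which are trivial on $H$. Then $T/H\cong\prod_jS(\lambda_j)$. Thus $N^{hH}\simeq C^*(T/H;N)^{hT}$ is obtained from $(k')^{hT}$ by coning off the $2r$ elements
\begin{equation}\label{eq:sop}
y_1-f_1,\ \dots,\ y_r-f_r,\ e(\lambda_1),\ \dots,\ e(\lambda_r).
\end{equation}
The spectrum $(k')^{hT}$ is even, and its $\pi_0$ is the regular local ring $R[[y_1,\dots,y_r]]$ of dimension $2r$. The ideal generated by \eqref{eq:sop} contains each $[p^{a_i}](y_i)$, because $\Lambda_G\subseteq\Lambda_H$. By our choice of the $f_i$, the sequence \eqref{eq:sop} is therefore a system of parameters, and hence a regular sequence. So $N^{hH}$ is even, it lies in $\cat A_k$, and $h(N^{hH})\ge1$ is the length of the quotient by \eqref{eq:sop}.

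Suppose $H$ has index $p$ in $H'\leq G$. We may choose the basis so that $p\lambda_1,\lambda_2,\dots,\lambda_r$ is a basis of $\Lambda_{H'}$. Over $R$, the class $e(p\lambda_1)=[p](e(\lambda_1))$ is divisible by $e(\lambda_1)^{p^n}$. Moreover, $e(\lambda_1)$ is not a zero divisor modulo the other members of \eqref{eq:sop}. Hence $h(N^{hH'})\ge p^nh(N^{hH})$. It follows that $h(N^{hG})\geq p^nh(N^{hH})$ for every $H<G$, and our choice of $n$ gives
\begin{equation}\label{eq:positive}
h(N^{hG})+\sum_{H<G}c_H\,h(N^{hH})>0 .
\end{equation}

\emph{The algebra.} Regard $N$ as an object of $\Fun(BG,\Mod_k)$. The elements of $\pi_0k^{hT}$ which act nilpotently on it form a radical ideal $J$. This ideal contains the $y_i-f_i$. It contains the $e(\lambda)$ with $\lambda\in\Lambda_G$, since these vanish on $BG$. Because $k'$ has a unital multiplication, $J$ also contains the kernel of the surjection $\pi_0k^{hT}\to R[[y_1,\dots,y_r]]$. The quotient by all these elements is an Artinian local ring. Hence $J$ contains $v_n,\dots,v_{n+r-1}$ and $y_1,\dots,y_r$.

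It follows that $N$ lies in the thick subcategory generated by the tensor product of $N$ with the cones of these $2r$ elements. That tensor product has as a tensor factor the algebra
\[
D:=C^*(T;\Fp[\beta^{\pm1}])\simeq k'/(v_n,\dots,v_{n+r-1})\otimes_k\cone(y_1)\otimes_k\cdots\otimes_k\cone(y_r).
\]
By Corollary~\ref{cor:modules}(b), $N$ admits a module structure over an iterated double $B$ of $D$, formed in $\Fun(BG,\Mod_k)$. Since $T$ is a finite free $G$-complex, every $D$-module lies in $\cat N_G$. Thus $B\in\cat N_G$ by Remark~\ref{rem:double}. Lemma~\ref{lem:functional} applies, and $h\Phi(\gamma(e_G))$ is the left-hand side of \eqref{eq:positive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Theorem~\ref{thm:upper} and Lemma~\ref{lem:dress} show that (b) implies (a), and (c) is a special case of (a).

Suppose that (b) fails. Then there is a subgroup $H=P\times C$ outside $\F$, where $P$ is a nontrivial abelian $p$-group for some prime $p$ and $C$ is cyclic of order prime to $p$. Take $B$ and $N$ for the group $P$ from Theorem~\ref{thm:lower}, and let $C$ act trivially on them. Then $B\in\cat N_H$, since $C^*(P;\Fp)$ is a retract of $C^*(H;\Fp)$. So we obtain an $H$-Galois algebra $\Gamma$ in $\cat T_B$, together with a functor $\Phi$.

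Every subgroup of $H$ is a product $P'\times C'$, and $N^{h(P'\times C')}\simeq N^{hP'}$. Under the isomorphism $\Omega(H)\cong\Omega(P)\otimes\Omega(C)$, the functional $h\Phi\gamma$ is thus the tensor product of the corresponding functional for $P$ with the functional counting the orbits of a $C$-set. By the orbit-counting lemma, the latter takes the value $\varphi(|C|)/|C|\neq0$ on $e_C$, where $\varphi$ is Euler's function. Since $e_H=e_P\otimes e_C$, we get $\gamma(e_H)\ne0$.

Now regard $G$ as a left $H$-set and put $\Gamma':=\Gamma(G)$, with $G$ acting by right translation. By Lemma~\ref{lem:gamma}, this is a $G$-Galois algebra in $\cat T_B$, and $\Gamma'(X)\simeq\Gamma(\operatorname{res}^G_HX)$ for every finite $G$-set $X$. The idempotent $e_H$ for $G$ restricts to the idempotent $e_H$ for $H$. By Lemma~\ref{lem:dress}, $\F$-descent fails along $\Gamma'$. Hence (a) fails.

If $G$ is a $p$-group then $C=1$, and $\cat T_B\simeq\Mod_{B^{hH}}$ by Proposition~\ref{prop:recognition}(b). So (c) fails as well.
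\end{proof}

\begin{Rem}
For extensions of $\Z$-algebras, Swan's induction theorem gives descent to the family of cyclic subgroups \cite[Theorem~F]{CMNN24}. For $p$-groups this family is also optimal among faithful Galois extensions. Indeed, in Example~\ref{exa:cyclic} we have $e_G=[G/G]-\frac1p[G/G']$, where $G'$ is the subgroup of index $p$, and so $h\Phi(\gamma(e_G))=a+1-a/p\ne0$.
\end{Rem}

\begin{Rem}
For a general finite group $G$, our results give two bounds on the smallest family which works for all faithful $G$-Galois extensions of \emph{ring spectra}. It contains the abelian subgroups of prime power order, and it is contained in the family of Theorem~\ref{thm:family}(b). We do not decide here whether the remaining subgroups $P\times C$ are needed, because the categories with which we detect them are not monogenic.
\end{Rem}

\end{document}
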